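# Cluster measures, Brownian loops and zeta-regularized determinants for the random-cluster model with $q<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<q<1$, the logarithm of the wired random-cluster partition function is minus the mass that a positive measure gives to the connected subsets of the domain. At the self-dual point this measure interpolates between random walk loops and critical percolation clusters. I prove that, for every such $q$, its outer boundaries converge to those of Brownian loops, with intensity $-c/2$, where $c\in(-2,0)$ is the central charge.

It follows that the free energy of any large domain with piecewise smooth boundary, averaged over the position of the lattice, has the curvature and corner terms predicted by Cardy and Peschel. For simply connected domains the shape-dependent constant is $-c/2$ times the logarithm of the zeta-regularized determinant of the Laplacian. The proof uses the recently established convergence of the interface to SLE.

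## 1 Introduction

Fix $0<q<1$ and consider Bernoulli bond percolation on $\mathbb Z^2$ with parameter $p=\sqrt q/(1+\sqrt q)$. For finite $S\subset\mathbb Z^2$, let $k_S$ be the number of open clusters contained in $S$, and put
$$Z(S)=\mathbb E\big[q^{k_S}\big].\tag{1}$$
This is the partition function of the self-dual random-cluster model on $S$ with wired boundary conditions. For bounded $\Omega\subset\mathbb R^2$, I write $Z(\Omega)=Z(\Omega\cap\mathbb Z^2)$. By the matrix-tree theorem, $q^{-|S|/2}Z(S)$ tends as $q\to0$ to the determinant of the discrete Dirichlet Laplacian on $S$. For $q>0$ there is no such formula, and for $q<1$ there is no FKG inequality either.

Möbius inversion defines weights $\nu(T)$ on nonempty finite sets by
$$\log Z(S)=-\sum_{T\subset S}\nu(T).\tag{2}$$
These weights are nonnegative and vanish unless $T$ is connected (Proposition 4). I call $\nu$ the *cluster measure*. Its two limits can be read off from (1) and (2).

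- As $q\to0$, $\nu(T)$ tends, for $|T|\ge2$, to the mass of the random walk loops with range $T$.
- As $q\to1$, $\nu(T)/(1-q)$ tends to the probability that $T$ is a cluster of critical percolation.

Set
$$\kappa=\frac{4\pi}{\arccos(-\sqrt q/2)}\in(6,8),\qquad c=\frac{(3\kappa-8)(6-\kappa)}{2\kappa}\in(-2,0),\qquad \lambda=-\frac c2 .$$
Let $\mathcal K$ be the space of compact connected planar sets with more than one point, with the Hausdorff metric. The *filling* of $T\in\mathcal K$ is the complement of the unbounded component of $\mathbb C\setminus T$. It is encoded by the conformal map $f_T$ from $\{|z|>1\}$ onto that component, with $f_T(\infty)=\infty$ and $f_T'(\infty)>0$.

Let $\nu_\delta$ be the image of $\nu$ under $T\mapsto\delta T$. Drawing each set with its edges and discarding singletons makes it a measure on $\mathcal K$. Let $\mu$ be the Brownian loop measure, normalized in (5) below.

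**Theorem 1.** *As $\delta\to0$, the measures $\nu_\delta$ are relatively compact for vague convergence on $\mathcal K$. Every subsequential limit has the same image under filling as $\lambda\mu$. In particular,*
$$\int\Phi(f_T)\,d\nu_\delta\longrightarrow-\frac c2\int\Phi(f_T)\,d\mu$$
*for every $\Phi$ that is continuous and compactly supported for the topology of locally uniform convergence.*

The outer boundary under $\mu$ is Werner's conformally invariant measure on simple loops, which are of $\mathrm{SLE}_{8/3}$ type [Wer08]. Brownian loops and percolation clusters are known to share this outer boundary in the continuum [LSW03, Wer08]. Theorem 1 joins them by a continuous family of lattice measures with the same property.

A *curvilinear polygon* is a bounded domain whose boundary is a finite disjoint union of Jordan curves, each made of finitely many arcs that are smooth up to their ends and meet at interior angles $\theta_j\in(0,2\pi)$. There need not be any corners. With $\chi$ the Euler characteristic, put
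$$a_2(\Omega)=\frac{\chi}{6}+\sum_j\frac{(\pi-\theta_j)^2}{24\pi\theta_j}.\tag{3}$$

**Theorem 2.** *Let $\Omega$ be a simply connected curvilinear polygon, with outer normal $n$ and Dirichlet Laplacian $\Delta_\Omega$. As $L\to\infty$,*
$$\int_{[0,1]^2}\log Z(L\Omega+\tau)\,d\tau=\alpha_0|\Omega|L^2+L\int_{\partial\Omega}\alpha_1(n)\,ds+\beta_\Omega(L)-\frac c2\log{\det}_\zeta\Delta_\Omega+o(1),\tag{4}$$
*where*

1. *the constant $\alpha_0$ and the function $\alpha_1$ depend only on $q$;*
2. *$\beta_\Omega(L)=\chi\beta(L)+\sum_j\beta_j(L)$, where $\beta$ does not depend on $\Omega$, and $\beta_j$ depends on $\Omega$ only through the tangent wedge at the $j$-th corner;*
3. *$\beta_\Omega(L)=c\,a_2(\Omega)\log L+o(\log L)$, and $\beta_\Omega(\ell L)-\beta_\Omega(L)\to c\,a_2(\Omega)\log\ell$ for each integer $\ell\ge1$.*

*If $\Omega$ has holes, the same holds with the last two terms of (4) replaced by $O(1)$.*

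*If $\Omega$ is a polygon with vertices in $\mathbb Z^2$ and $L$ is an integer, all of this holds for $\log Z(L\Omega)$ itself, with $\#(L\Omega\cap\mathbb Z^2)$ in place of $|\Omega|L^2$ and with other functions $\beta,\beta_j$.*

For a smooth Jordan domain with Riemann map $f:\mathbb D\to\Omega$, the Polyakov–Alvarez formula [OPS88] evaluates the determinant term. Up to a constant independent of $\Omega$, it equals
$$\frac{c}{24\pi}\Big(\int_{\mathbb D}|f''/f'|^2+4\pi\log|f'(0)|\Big).$$
Thus the conformal anomaly is the limit of a difference of lattice free energies, once the area and boundary terms are removed. We also obtain the prediction of [BCN86, Aff86] for strips.

**Corollary 3.** *As $m\to\infty$,*
$$\lim_{n\to\infty}\frac1n\log Z(\{1,\dots,m\}\times\{1,\dots,n\})=\alpha_0m+2\alpha_1(e_1)+\frac{\pi c}{24m}+o(1/m).$$

The logarithmic term in (4) was predicted for general critical models by Cardy and Peschel [CP88]. For the discrete Laplacian, such expansions were obtained for rectangles by Duplantier and David [DD88] and for rectilinear polygons by Kenyon [Ken00]. They were extended to tiled flat surfaces by Finski [Fin22] and by Izyurov and Khristoforov [IK22], and to lattice polygons by Greenblatt [Gre23]. Greenblatt's theorem corresponds to $q=0$ in the last sentence of Theorem 2. The case $q=0$ of Theorem 1 follows from [LT07]. At the other end, the corner term for the number of percolation clusters was predicted in [KIC12]. Giuliani and Mastropietro [GM13] obtained the central charge of weakly perturbed Ising models from finite-size corrections in a periodic geometry. I know of no earlier derivation of the curvature term, or of the Polyakov–Alvarez formula, for an interacting lattice model.

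Two ingredients come from OpenAI's paper [Ope26]. One is the convergence of the interface to $\mathrm{SLE}_\kappa$. The other is the positivity of the expansion of $-\log Z$, which is traced there to [JS09, SS05] and used as a substitute for FKG; I include a short proof. In the continuum, the relation between SLE, Brownian loops and determinants is due to [LSW03, LW04, Dub09]. The new step is to use that relation in reverse and determine the lattice measure from the law of the interface.

Section 2 constructs $\nu$. Section 3 compares the interfaces in two domains, and Section 4 deduces Theorem 1. Section 5 treats small clusters by reference geometries, following [Kac66, Gre23]. Section 6 proves Theorem 2 and Corollary 3.

The results have the following limitations.

1. They rest on the main theorem of the preprint [Ope26], stated below as Theorem 6. It is used only in Proposition 8.
2. That theorem has no rate, and I do not prove that $\beta_\Omega(L)-c\,a_2\log L$ converges. This term cancels between domains with the same topology and the same corners.
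3. Curved boundaries are treated after averaging. The singletons in (2) alone contribute a multiple of the number of lattice points in $L\Omega$, whose fluctuations are unbounded for a disk.
4. Only the filling of the limit of $\nu_\delta$ is identified. This is why the constant term is not obtained for domains with holes.
5. For $q>1$ some of the weights $\nu(T)$ are negative, and the method does not apply.

## 2 Partition functions, clusters, and loop measures

**Proposition 4** (cf. [Ope26]). *The weights $\nu(T)$ are nonnegative and invariant under the symmetries of $\mathbb Z^2$. They vanish unless $T$ is connected, and $\sum_{T\ni0}\nu(T)\le\log(1/q)$.*

*Proof.* Let $Q=q-1$ and $v=p/(1-p)$. Write $q^{k_S}=(1+Q)^{k_S}$ as a sum over collections of clusters, and let $X$ be the union of a collection. Let $E(X)$ be the set of edges inside $X$; then $4|X|-2|E(X)|$ edges leave $X$. If $k(X,\omega)$ counts the components of the graph $(X,\omega)$, we obtain
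$$Z(S)=\sum_{X\subset S}(1-p)^{4|X|}(1+v)^{|E(X)|}\sum_{\omega\subset E(X)}v^{|\omega|}Q^{k(X,\omega)}.$$
Expanding $(1+v)^{|E(X)\setminus\omega|}$ as a sum over edge sets $F\supset\omega$ gives
$$Z(S)=\sum_{X\subset S}\ \sum_{F\subset E(X)}(1-p)^{4|X|}v^{|F|}\,Y(X,F),\qquad Y(X,F)=\sum_{\omega\subset F}(1+v)^{|\omega|}Q^{k(X,\omega)}.$$

The polynomial $Y$ is multiplicative over components. It is negative for every connected multigraph $\Gamma$, by induction on the number of edges:

- a single vertex gives $Q<0$;
- a loop contributes a factor $2+v$;
- for a bridge $e$, $Y(\Gamma)=(Q+1+v)Y(\Gamma/e)$, and $Q+1+v>0$;
- for any other edge, $Y(\Gamma)=Y(\Gamma\setminus e)+(1+v)Y(\Gamma/e)$.

So $Z(S)$ is a sum over families of vertex-disjoint connected subgraphs $\Gamma$ of $S$, each with a weight $-a(\Gamma)<0$.

We now show $\nu(T)\ge0$ by induction on $|T|$. Fix $i\in T$. Call a function of $S\subset T\setminus\{i\}$ *positive* if it is a nonnegative combination of the indicators $\mathbf 1\{X\subset S\}$. Such functions are closed under sums, products and pointwise limits. Separating the subgraph that contains $i$, with vertex set $V(\Gamma)$, gives
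$$\frac{Z(S\cup\{i\})}{Z(S)}=1-f(S),\qquad f(S)=\sum_{\Gamma\ni i}a(\Gamma)\,\mathbf 1\{V(\Gamma)\setminus\{i\}\subset S\}\,\frac{Z(S\setminus V(\Gamma))}{Z(S)}.$$
The last ratio is the exponential of $\sum\nu(X)$, summed over the $X\subset S$ that meet $V(\Gamma)$. By the induction hypothesis it is positive in the above sense, and hence so is $f$. Since $Z>0$, we have $f<1$. Therefore
$$\sum_{X\subset S}\nu(X\cup\{i\})=-\log(1-f(S))=\sum_{j\ge1}f(S)^j/j$$
is a positive function. Uniqueness of its coefficients gives $\nu(T)\ge0$.

Invariance is clear. Since $Z(S)$ factorizes over the components of $S$, $\nu$ vanishes on disconnected sets. Finally, $k_S-k_{S\setminus\{0\}}\le1$ gives $Z(S\setminus\{0\})/Z(S)\le1/q$, which is the last assertion. ∎

Let $\nu_0$ be the restriction of $\nu$ to sets whose lexicographically first point is $0$. It is a finite measure on shapes, and $\nu$ is the sum of its translates.

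Let $B$ be the trace of a standard planar Brownian bridge from $0$ to $0$ of duration $2$. The Brownian loop measure [LW04] is given by
$$\int\Phi\,d\mu=\int_{\mathbb R^2}dx\int\Phi(x+T)\,d\mu_0(T),\qquad \int\Phi\,d\mu_0=\int_0^\infty\mathbb E\,\Phi(\sqrt t\,B)\,\frac{dt}{4\pi t^2}.\tag{5}$$
For any measure $m$, I write $m(\Phi;E)=\int_E\Phi\,dm$. For a lattice set, "$T\subset V$" refers to its vertices.

Call a bounded open set $V$ *regular* if each of its boundary points is a vertex of an open triangle disjoint from $\overline V$.

**Lemma 5.** *If $V$ is regular and $m$ is a translation-invariant Radon measure on $\mathcal K$, then $m(T\subset\overline V,\ T\not\subset V)=0$.*

*Proof.* Fix $T$, and let $N$ be the set of $x$ for which $x+T$ lies in this event. If $x\in N$, some $y\in T$ has $x+y\in\partial V$. Moving $x$ so that $x+y$ enters the exterior triangle takes $x$ out of $N$. Thus $N$ has no density points, so it has area zero. Now apply Fubini's theorem. ∎

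## 3 Interfaces, SLE, and changes of domain

Let $D$ be a bounded Jordan domain with smooth boundary. Two marked points $a,b$ divide $\partial D$ into a *wired* and a *free* arc. Let $D_\delta$ be the union of the closed squares of $\delta\mathbb Z^2$ contained in $D$. For small $\delta$ it is bounded by a simple lattice polygon, which converges uniformly to $\partial D$. Mark the boundary vertices nearest to $a$ and $b$.

Let $\phi$ be the random-cluster measure with parameters $p,q$ on the edges of $D_\delta$, with the vertices of the wired arc identified. Its *interface* $\gamma$ is the medial path between the marked points that separates the cluster of the wired arc from the dual cluster of the free arc.

**Theorem 6** ([Ope26], main theorem). *Let $0<q<1$. Suppose a smooth marked Jordan domain $(D;a,b)$ is approximated by simple nearest-neighbor polygons whose marked boundary parametrizations converge uniformly. Then the interface converges in law to chordal $\mathrm{SLE}_\kappa$ in $(D;a,b)$, for the uniform distance between curves modulo increasing reparametrization.*

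Now let $D'\subset D$ be a second smooth Jordan domain, such that $A=\overline{D\setminus D'}$ is connected and disjoint from the closed free arc. Primes will refer to $D'$. Let $P,P'$ be the two SLE laws, and set
$$\Lambda(X)=\mu(T\subset D,\ T\text{ meets both }A\text{ and }X).$$
A *crosscut* in this section is a smooth simple arc $\eta$ from $a$ to $b$ in $D$, transversal to $\partial D$ and disjoint from $A$. Write $U$ for the side of $\eta$ adjacent to the wired arc, and $N_\varepsilon(\eta)$ for the $\varepsilon$-neighborhood of $\eta$. The next lemma is proved in Appendix A.

**Lemma 7.** *(i) On the event $\{\gamma\cap A=\emptyset\}$ we have $dP'=C_0\,e^{-\lambda\Lambda(\gamma)}dP$, where $C_0>0$ is a constant.*

*(ii) $P(\gamma\subset N_\varepsilon(\eta))>0$ for every crosscut $\eta$ and every $\varepsilon>0$.*

Let $V_\delta$ and $V'_\delta$ be the sets of interior vertices of $D_\delta$ and $D'_\delta$, and let $A_\delta=V_\delta\setminus V'_\delta$. For $S\subset V_\delta$ put
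$$m(S)=\nu_\delta(T\subset S,\ T\cap A_\delta\ne\emptyset)=\log\frac{Z(S\setminus A_\delta)}{Z(S)}.$$
Here singletons are included, and $Z$ is transported to $\delta\mathbb Z^2$. By Proposition 4, $m$ is increasing in $S$.

**Proposition 8.** *There are numbers $C_\delta$, independent of $\eta$, with the following property. For every crosscut $\eta$ there is a function $\varepsilon=\varepsilon(\delta)\to0$ such that the sets $S^-=V_\delta\cap(U\setminus N_\varepsilon(\eta))$ and $S^+=V_\delta\cap(U\cup N_\varepsilon(\eta))$ satisfy*
$$m(S^-)-o(1)\le C_\delta-\lambda\Lambda(\eta)\le m(S^+)+o(1).$$

*Proof.* First fix a small $\varepsilon$, and let $\mathcal T=\{\gamma\subset N_{\varepsilon/2}(\eta)\}$.

Add $A_\delta$ to the wired set. The edges of $D_\delta$ outside $D'_\delta$ become loops, and the remaining edges have the law $\phi'$. The weight of each configuration is multiplied by $q^{-k}$, where $k$ counts the clusters that meet $A_\delta$ but not the wired arc. The interfaces of the two domains coincide until they come near $A$, so $\mathcal T$ is the same event for both. Hence
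$$\phi'(\mathcal T)=\phi(q^{-k};\mathcal T)/\phi(q^{-k}).$$

Condition on $\gamma\in\mathcal T$. Let $S_\gamma$ be the set of vertices on the wired side of $\gamma$ that are neither on the wired arc nor adjacent to $\gamma$. The vertices adjacent to $\gamma$ on that side are joined to the wired arc by open edges that $\gamma$ reveals. No edge incident to $S_\gamma$ is revealed. By the domain Markov property, these edges have the wired law on $S_\gamma$. Since $A_\delta\subset S_\gamma$,
$$\phi(q^{-k}\mid\gamma)=Z(S_\gamma\setminus A_\delta)/Z(S_\gamma)=e^{m(S_\gamma)}.$$
For small $\delta$ we have $S^-\subset S_\gamma\subset S^+$. Monotonicity then gives
$$m(S^-)\le\log\phi(q^{-k})+\log\frac{\phi'(\mathcal T)}{\phi(\mathcal T)}\le m(S^+).\tag{6}$$

For all but countably many $\varepsilon$, the event $\mathcal T$ is a continuity set for both $P$ and $P'$. By Theorem 6 and Lemma 7, the ratio in (6) converges to $C_0\,P(e^{-\lambda\Lambda(\gamma)}\mid\mathcal T)$. On $\mathcal T$,
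$$\Lambda\big(D\setminus(U\cup N_\varepsilon(\eta))\big)\le\Lambda(\gamma)\le\Lambda(N_\varepsilon(\eta)),$$
because $\gamma$ separates the first set from $A$. Both bounds tend to $\Lambda(\eta)$ as $\varepsilon\to0$; for the lower one, apply Lemma 5 to $U$. Put $C_\delta=\log\phi(q^{-k})+\log C_0$, and let $\varepsilon$ tend to zero slowly enough with $\delta$. ∎

Take two crosscuts with $U_1\subset U_2$ and subtract. The unknown $C_\delta$ disappears:
$$m(S_2^-)-m(S_1^+)-o(1)\le\lambda\,\mu(T\subset U_2,\ T\not\subset U_1,\ T\not\subset D')\le m(S_2^+)-m(S_1^-)+o(1).\tag{7}$$

## 4 Large scales: convergence of the cluster measure

Near $a$ and $b$, the set $S_1^+$ is not contained in $S_2^-$, so (7) does not directly bound any mass from above. Translation invariance lets us absorb the resulting error.

**Lemma 9.** *There is a constant $C$ such that $\nu_0(\operatorname{diam}T\ge r)\le Cr^{-2}$ for all $r>0$.*

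*Proof.* Let $\|T\|$ be the longer side of the bounding box of $T$, and put
$$u(L)=L^2\,\nu_0(0.6L\le\|T\|\le0.7L),\qquad u^*(L)=\sup_{L'\le L}u(L')\le L^2\log(1/q).$$
It suffices to show that $u^*$ is bounded.

Take $\delta=1/L$, let $D$ be the unit disk with $a,b=\pm i$, and wire the left arc. Choose $D'$ so that $D\cap\{x\le-\frac12\}\subset A\subset\{x\le-\frac14\}$. Let $\eta_1$ be the vertical diameter. Let $\eta_2$ lie to its right, with $U_2$ containing the disk of radius $0.8$ about $0$. The first inequality in (7) gives $I_1\le C+I_2$, where
$$I_1=\nu_\delta(T\subset S_2^-,\ T\not\subset S_1^+,\ T\cap A_\delta\ne\emptyset),\qquad I_2=\nu_\delta(T\subset S_1^+,\ T\not\subset S_2^-,\ T\cap A_\delta\ne\emptyset).$$

By symmetry, at least half the mass counted by $u(L)$ comes from shapes whose longer side is horizontal. After rescaling, such a shape contributes to $I_1$ whenever the lower left corner of its bounding box lies in $[-0.56,-0.51]\times[-0.4,-0.35]$. So $u(L)\le CI_1$.

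The set $S_1^+\setminus S_2^-$ lies within a distance $\varepsilon'=o(1)$ of $\{a,b\}$. A shape contributing to $I_2$ therefore has $L/5\le\|T\|\le2L$. Its rescaled copy lies in $D$ and comes within $\varepsilon'$ of $\partial D$. The translations placing a given shape in $D$ form a bounded convex set, and those just described lie within $\varepsilon'$ of its boundary. There are at most $C(\varepsilon'+\delta)L^2$ such lattice translations. Hence $I_2\le o(1)\,u^*(4L)$.

It follows that $u^*(L)\le C'+u^*(4L)/32$ for all $L$. Iterating $j$ times gives $u^*(L)\le2C'+2^{-j}L^2\log(1/q)$. Let $j\to\infty$. ∎

*Proof of Theorem 1.* A subset of $\mathcal K$ is relatively compact when its members lie in a fixed ball and have diameters bounded below. Lemma 9 bounds $\nu_\delta$ uniformly on such sets, which gives relative compactness. Let $\nu_*$ be a subsequential limit. It is translation invariant. Put $\sigma=\nu_*-\lambda\mu$.

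We will use the following remark here and in Section 6.

> $(\ast)$ Let $V$ be regular. Suppose the sets $S_\delta\subset\delta\mathbb Z^2$ eventually contain the lattice points of each compact subset of $V$, and eventually lie in each neighborhood of $\overline V$. If $T_\delta\to T$, then $\mathbf 1\{T_\delta\subset S_\delta\}\to\mathbf 1\{T\subset V\}$, unless $T$ is in the $\nu_*$-null event of Lemma 5. So vague convergence extends to bounded functions built from finitely many such indicators and supported in a fixed compact subset of $\mathcal K$.

*Step 1: smooth domains.* Each outer member of (7) is, up to $o(1)$, the $\nu_\delta$-integral of a function of the form
$$\mathbf 1\{T\subset S_2\}-\mathbf 1\{T\subset S_2\cap V_\delta'\}-\mathbf 1\{T\subset S_1\}+\mathbf 1\{T\subset S_1\cap V'_\delta\}.$$
This function vanishes unless $T$ meets both $A_\delta$ and $S_1\triangle S_2$, and the distance between these sets is bounded below. By $(\ast)$, both members have the same limit, and
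$$\sigma(T\subset U_2,\ T\not\subset U_1,\ T\not\subset D')=0.\tag{8}$$

*Step 2: polygons.* Let $\Pi$ be the interior of a simple polygon. Let $s_1,s_2$ be straight chords of $\Pi$ with disjoint closures, not ending at vertices. We claim that
$$\sigma(T\subset\Pi,\ T\text{ meets both }s_1\text{ and }s_2)=0.\tag{9}$$
Exhaust $\Pi$ by smooth Jordan domains $D$ whose boundaries cross each chord transversally at exactly two points. In each of them make the following choices:

- $\eta_1=s_2\cap D$, with the wired arc on the side of $s_1$;
- $\eta_2$ runs close to the free arc;
- $D'$ is the side of $s_1$ containing $\eta_1$, with its two corners rounded.

Since $T$ is compact and connected, the indicator of the event in (8) converges pointwise to that of the event in (9). All these events lie in one compact subset of $\mathcal K$, so dominated convergence gives (9).

*Step 3: strips.* For $s<t$, let $E_{s,t}$ be the event that $T$ meets both lines $x=s$ and $x=t$. We claim that
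$$\sigma(E_{s,t}\cap\{T\subset\Pi\})=0.\tag{10}$$

Suppose first that the closed strip contains no vertex of $\Pi$. It then meets $\Pi$ in finitely many trapezoids, and the event says that $T\subset\Pi$ crosses at least one of them. The part of the event where $T$ crosses the first trapezoid has $\sigma$-measure zero by (9). On the rest, $T$ lies in exactly one of the two subpolygons formed by that trapezoid together with one side of it, and crosses one of the other trapezoids there. Induction on the number of trapezoids gives (10).

In general, choose $[s',t']\subset(s,t)$ so that the corresponding closed strip contains no vertex. The indicator of the event in (10) is $\mathbf 1_{E_{s',t'}}$ times
$$\mathbf 1\{T\subset\Pi\}-\mathbf 1\{T\subset\Pi\cap\{x<t\}\}-\mathbf 1\{T\subset\Pi\cap\{x>s\}\}+\mathbf 1\{T\subset\Pi\cap\{s<x<t\}\}.$$
Every component of an intersection of two Jordan domains is a Jordan domain. So the first case applies to each component of these four sets.

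*Step 4: identification.* By the same fact, the events $\{T\subset\Pi\}$, with $\Pi$ a finite disjoint union of simple polygons, are closed under intersection. They are Borel conditions on $f_T$. Countably many of them separate fillings, since a filled continuum is the intersection of the rational simple polygons containing it. They therefore generate the Borel $\sigma$-algebra of the maps $f_T$.

By (10), the images of $\nu_*$ and $\lambda\mu$ agree on $E_{s,t}\cap\{T\subset(-R,R)^2\}$, where both are finite. Countably many such sets, together with their horizontal analogues, cover $\mathcal K$. So the two images are equal.

Finally, $T\mapsto f_T$ is continuous by Carathéodory's kernel theorem. It is proper, because the first two Laurent coefficients of $f_T$ control the diameter and position of $T$. This gives the last assertion. ∎

Let $\Phi$ be a translation-invariant function of the convex hull of $T$. Suppose it is continuous off a $\mu$-null set, vanishes for small $\operatorname{diam}T$, and is bounded by $C\operatorname{diam}T$. Then
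$$L^2\int\Phi(T/L)\,d\nu_0\longrightarrow\lambda\int\Phi\,d\mu_0.\tag{11}$$
To see this, apply Theorem 1 to $\Phi(T)\psi(z_T)$ restricted to $\operatorname{diam}T\le R$. Here $z_T$ is the center of the bounding box, and $\psi$ is a bump function with integral one. The remaining part is $O(1/R)$ by Lemma 9.

## 5 Small scales: reference geometries

Let $\Omega$ be a curvilinear polygon, and let $T\ni0$ be any compact set, with diameter $r$. Put
$$\Omega\ominus T=\{x:x+T\subset\Omega\},\qquad h(\vartheta)=\max_{y\in T}\,y\cdot(\cos\vartheta,\sin\vartheta).$$
Orient $\partial\Omega$ with $\Omega$ on the left. Let $\vartheta(s)$ be the angle of the outer normal $n$, let $\hat t$ be the unit tangent, and let $K=d\vartheta/ds$ be the curvature. Define
$$H(T)=\int_{\partial\Omega}h(\vartheta(s))\,ds.$$
This is invariant under translations of $T$, because $\int n\,ds=0$. The next lemma is a version of Steiner's formula for erosions (compare [Mat78]), with an error that is uniform in $T$.

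**Lemma 10.** *There are functions $g_j(T)$ depending only on the tangent wedge at the $j$-th corner, homogeneous of degree two and bounded by $Cr^2$, such that $G(T)=\chi\,|\operatorname{conv}T|+\sum_jg_j(T)$ satisfies*
$$\big|\,|\Omega\ominus T|-|\Omega|+H(T)-G(T)\,\big|\le Cr^{7/3}.$$

*Proof.* The bound is trivial unless $r$ is small. Call $x\in\Omega$ *bad* if $x+T\not\subset\Omega$. Bad points lie within $r$ of $\partial\Omega$. Cut this layer along the normals at arclength $Mr$ from each corner. Take $M=M(\Omega)$ so large that, away from the corner pieces, only one arc is within reach of $x+T$.

*Arcs.* Consider the point $x$ at depth $u$ along the normal at $s$. Writing the boundary as a graph over its tangent, we see that $x$ is bad exactly when $u\le d(s)$, where
$$d(s)=\max_{y\in T}\Big[y\cdot n+\tfrac K2(y\cdot\hat t)^2\Big]+O(r^3).$$
The bad area along the arc is $\int(d-\frac K2d^2)\,ds$.

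Let $y_1$ attain this maximum, and let $y_0$ maximize $y\cdot n$. Then $y_0\cdot\hat t=h'(\vartheta)$, except for countably many $\vartheta$, and $K=0$ almost everywhere on the preimage of those values. So for almost every $s$,
$$d=h+\tfrac K2h'^2+e+O(r^3),\qquad 0\le e\le|K|\,r\,|(y_1-y_0)\cdot\hat t|.$$

Both points satisfy $y\cdot n\ge h(\vartheta)-Cr^2$. For $0<\varphi<1$, the definition of $h(\vartheta\pm\varphi)$ then gives
$$\pm(y\cdot\hat t)\sin\varphi\le h(\vartheta\pm\varphi)-h(\vartheta)\cos\varphi+Cr^2.$$
Consequently
$$|(y_1-y_0)\cdot\hat t|\sin\varphi\le J(\vartheta)+2Cr^2,\qquad J(\vartheta)=h(\vartheta+\varphi)+h(\vartheta-\varphi)-2h(\vartheta)\cos\varphi.$$
Here $0\le J\le Cr\varphi$ and $\int_0^{2\pi}J\,d\vartheta\le Cr\varphi^2$. Since $KJ(\vartheta(s))$ is the $s$-derivative of a primitive of $J$, integration by parts gives $\int K^2J\,ds\le Cr\varphi^2$. By Cauchy–Schwarz, $\int|K|J\,ds\le Cr\varphi^{3/2}$. Taking $\varphi=r^{2/3}$, we get
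$$\int e\,ds\le Cr\,(r\varphi^{1/2}+r^2/\varphi)\le Cr^{7/3}.$$
With $g=\frac12(h^2-h'^2)$, the bad area along the arc is therefore
$$\int h\,ds-\int Kg\,ds+O(r^{7/3}).$$

*Corners.* Let $W$ be the tangent wedge at a corner, with normal angles $\vartheta_\pm$. Define $g_W(T)$ as $Mr\,(h(\vartheta_-)+h(\vartheta_+))$ minus the bad area in the corresponding corner piece of $W$. This does not depend on $M$ once $M$ is large. It is homogeneous of degree two and bounded by $Cr^2$.

Let $w$ be the unit vector along the inner bisector. Within distance $O(r)$ of the corner, $\Omega$ lies between the wedges $W\pm Cr^2w$. So $\Omega\ominus T$ lies there between the same translates of $W\ominus T$. Both $W$ and $W\ominus T$ are mapped into themselves by positive translations along $w$. Each line parallel to $w$ therefore meets the region between the two translates in length $O(r^2)$. Hence the bad areas of $\Omega$ and $W$ in the corner piece differ by $O(r^3)$. The displacement of the cutting normals also costs $O(r^3)$, as does extending the arc integrals up to the corner.

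Adding up,
$$|\Omega\ominus T|=|\Omega|-H(T)+\sum_{\rm arcs}\int g\,d\vartheta+\sum_jg_{W_j}(T)+O(r^{7/3}).$$
At each corner, insert the integral of $g$ over the signed angle $\pi-\theta_j$ through which the normal turns. The angular integrals then total $\chi\int_0^{2\pi}g\,d\vartheta=\chi|\operatorname{conv}T|$. Subtracting the inserted integral from $g_{W_j}$ defines $g_j$. ∎

**Lemma 11.** *Let $\Omega$ be a polygon with vertices in $\mathbb Z^2$, let $L$ be a positive integer, and let $0\in T\subset\mathbb Z^2$. There are $\varepsilon_0>0$ and functions $\tilde g_j(T)$, the latter depending only on the wedges and bounded by $Cr^2$, such that for $r\le\varepsilon_0L$*
$$\#\{x\in\mathbb Z^2:x+T\subset L\Omega\}=\#(L\Omega\cap\mathbb Z^2)-LH(T)+\sum_j\tilde g_j(T).$$

*Proof.* For a singleton take $\tilde g_j=0$. Otherwise cut the boundary layer as before, at lattice points of the sides, and use half-open pieces.

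Consider a side whose primitive lattice vector has length $\rho$. The lattice points lie on lines parallel to it with spacing $1/\rho$, and each line carries one point per length $\rho$. A point at depth $u$ is bad when $0<u\le h$, and $h\rho$ is an integer. So there are exactly $h$ bad points per unit length of the side. Each corner piece is a lattice translate of a piece of its wedge, and we define $\tilde g_j$ like $g_W$, with a count in place of an area. ∎

## 6 Concluding the proof of Theorem 2

The averaged case and the lattice polygon case can be treated together, with the following notation.

| | Averaged case | Lattice polygons |
|---|---|---|
| $N_L(T)$ | $\lvert L\Omega\ominus T\rvert$ | $\#\{x\in\mathbb Z^2:x+T\subset L\Omega\}$ |
| $V_L$ | $\lvert\Omega\rvert L^2$ | $\#(L\Omega\cap\mathbb Z^2)$ |
| $\hat G$ | $G$ | $\sum_j\tilde g_j$ |

Put $R_L=N_L-V_L+LH$. Lemma 10 after rescaling, or Lemma 11, gives
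$$|\hat G|\le Cr^2,\qquad|R_L-\hat G|\le Cr^{7/3}L^{-1/3},\qquad|R_L|\le CLr\ \text{ for }r\ge L.\tag{12}$$
The continuum remainder $R^\infty_\ell(T)=|\ell\Omega\ominus T|-\ell^2|\Omega|+\ell H(T)$ satisfies the same bounds, with $G$ and $\ell$ in place of $\hat G$ and $L$.

Define
$$\alpha_0=-\nu_0(1),\qquad\alpha_1(n)=\tfrac12\int\Big(\max_{y\in T}y\cdot n-\min_{y\in T}y\cdot n\Big)\,d\nu_0(T).$$
The second integral is finite by Lemma 9. Invariance of $\nu$ under $T\mapsto-T$ gives $\nu_0(H)=\int\alpha_1\,ds$. By (2), the free energy in either case is exactly
$$-\nu_0(N_L)=\alpha_0V_L+L\int_{\partial\Omega}\alpha_1(n)\,ds-\nu_0(R_L).\tag{13}$$

**The continuum terms.** The Feynman–Kac formula gives $\operatorname{Tr}e^{-t\Delta_\Omega}=(4\pi t)^{-1}\mathbb E|\Omega\ominus\sqrt tB|$. Hence, by Lemma 10,
$$\operatorname{Tr}e^{-t\Delta_\Omega}=\frac{a_0}t+\frac{a_1}{\sqrt t}+a_2+O(t^{1/6}),\qquad a_0=\frac{|\Omega|}{4\pi},\quad a_1=-\frac{\mathbb EH(B)}{4\pi},\quad a_2=\frac{\mathbb EG(B)}{4\pi}.$$
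The constant term of this expansion is known to be $\frac1{12\pi}\int K\,ds+\sum_j\frac{\pi^2-\theta_j^2}{24\pi\theta_j}$ [Kac66, NRS19]. By Gauss–Bonnet it equals (3). From (5) and the homogeneity of $G$,
$$\mu_0(G;\varepsilon<r\le1)=2a_2\log(1/\varepsilon).\tag{14}$$

Let $\gamma_E$ be Euler's constant. Analytic continuation of the Mellin transform of the heat trace, as in [Gre23, Section 2], gives
$$-\log{\det}_\zeta\Delta_\Omega=\int_0^\infty\Big(\operatorname{Tr}e^{-t\Delta_\Omega}-\frac{a_0}t-\frac{a_1}{\sqrt t}-a_2\mathbf 1\{t\le e^{-\gamma_E}\}\Big)\frac{dt}t.$$
The right side is the $\mu_0$-integral of $R_1^\infty-G\,\mathbf 1\{t\le e^{-\gamma_E}\}$. Replacing the cutoff in $t$ by a cutoff in diameter yields
$$\mu_0\big(R_1^\infty-G\,\mathbf 1\{r\le1\}\big)=-\log{\det}_\zeta\Delta_\Omega+b_\Omega,\qquad b_\Omega=\frac{\mathbb E\big[G(B)(2\log\operatorname{diam}B-\gamma_E)\big]}{4\pi}.\tag{15}$$

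**Convergence of the remainder.** Let $\ell\ge1$ be an integer and $0<\varepsilon<\varepsilon'\le\infty$. Suppose every hole of $\ell\Omega$ has diameter greater than $\varepsilon'$. Then
$$\nu_0(R_{\ell L};\varepsilon L<r\le\varepsilon'L)\longrightarrow\lambda\,\mu_0(R_\ell^\infty;\varepsilon<r\le\varepsilon').\tag{16}$$
Indeed, with $\delta=1/L$, the contribution of $N_{\ell L}$ is the $\nu_\delta$-mass of $\{T\subset\ell\Omega+\delta\tau,\ \varepsilon<r\le\varepsilon'\}$, either averaged over $\tau$ or at $\tau=0$. For continua with these diameters, being contained in $\ell\Omega$ depends only on the filling. So Theorem 1 and $(\ast)$ apply. The other two terms of $R_{\ell L}$ converge by (11).

Take $\varepsilon'=1$ and let $\ell\to\infty$. By (12) and Lemma 9, replacing the remainders by $\hat G$ and $G$ costs $O(\ell^{-1/3})$. Together with (14), this gives
$$\nu_0(\hat G;\varepsilon L<r\le L)\longrightarrow2\lambda a_2\log(1/\varepsilon).\tag{17}$$

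Now define
$$\beta_\Omega(L)=-\nu_0(\hat G;r\le L)-\lambda b_\Omega.$$
Both terms are linear in $\hat G$ or $G$, so $\beta_\Omega$ has the form stated in point 2. Since $-2\lambda=c$, (17) gives the limit of $\beta_\Omega(\ell L)-\beta_\Omega(L)$ in point 3. The variation of $\beta_\Omega$ on $[L,2L]$ is bounded, by (12) and Lemma 9. Summing over dyadic scales gives $\beta_\Omega(L)=c\,a_2\log L+o(\log L)$.

It remains to study $\nu_0(R_L-\hat G\,\mathbf 1\{r\le L\})$. By (12) and Lemma 9 it is bounded, which proves the assertion about domains with holes. By the same estimates, its part with $r\le\varepsilon L$ is $O(\varepsilon^{1/3})$ uniformly in $L$, and so is the corresponding part of the integral in (15).

If $\Omega$ is simply connected, the part with $r>\varepsilon L$ converges by (17) and by (16) with $\ell=1$ and $\varepsilon'=\infty$. Letting $\varepsilon\to0$ and using (15), we get
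$$\nu_0(R_L)=-\beta_\Omega(L)-\lambda\log{\det}_\zeta\Delta_\Omega+o(1).$$
Inserting this in (13) proves Theorem 2. ∎

*Proof of Corollary 3.* Let $w$ be the horizontal width of $T$. By (2) and dominated convergence, the limit in $n$ equals
$$-\nu_0((m-w)_+)=\alpha_0m+2\alpha_1(e_1)-\nu_0((w-m)_+).$$
By (11), $m\,\nu_0((w-m)_+)\to\lambda\,\mu_0((w-1)_+)$. The range of a standard one-dimensional bridge of unit duration has second moment $\pi^2/6$, so $\mathbb E\,w(B)^2=\pi^2/3$. Then (5) gives $\mu_0(w>x)=\pi/(12x^2)$, and the last limit is $\lambda\pi/12=-\pi c/24$. ∎

## Appendix A. Two facts about SLE

This appendix proves Lemma 7. Part (i) is conformal restriction [LSW03], with some care at the time when the curve swallows $A$. Let $D_t$ be the component of $D\setminus\gamma[0,t]$ adjacent to $b$, and let $F_t$ map $(D_t;\gamma(t),b)$ conformally to $(\mathbb H;0,\infty)$.

Both parts use one geometric observation. Let $X\subset\overline D$ be a continuum that meets exactly one of the two boundary arcs and avoids $a$ and $b$. Let $z$ be either $b$ or a point of that arc between $X$ and $b$. Let $t$ be the first time $\gamma$ comes within $\varepsilon$ of $z$, and suppose that $\gamma[0,t]$ neither meets $X$ nor separates it from $b$.

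The $\varepsilon$-disk about $z$ then contains a crosscut of $D_t$ from $\gamma(t)$ to $z$. This crosscut separates $X$ from the opposite side of $\partial D_t$. So the extremal distance from $F_t(X)$ to the opposite half-axis is at least $(2\pi)^{-1}\log(\operatorname{dist}(z,X)/\varepsilon)$. By reflection and Teichmüller's modulus estimate,
$$\frac{\operatorname{diam}F_t(X)}{\operatorname{dist}(0,F_t(X))}\longrightarrow0\quad\text{as }\varepsilon\to0,\text{ uniformly in }\gamma.\tag{18}$$

*Proof of (i).* Let $\tau$ be the first time $\gamma$ hits $A$ or separates it from $b$. Since $\kappa>4$, this time is finite under both laws. For $t<\tau$, let $\Psi_t$ map $\mathbb H\setminus F_t(A)$ onto $\mathbb H$, with $\Psi_t(0)=0$ and $\Psi_t(z)\sim z$ at infinity. The process
$$M_t=\Psi_t'(0)^{(6-\kappa)/2\kappa}\,e^{-\lambda\Lambda(\gamma[0,t])}$$
is a local martingale under $P$. At stopping times up to which it is bounded above and below and the curve stays away from $A$, weighting by $M/M_0$ gives $P'$. See [LSW03, Proposition 5.3] for the martingale, [LW04] for its expression in terms of loops, and [Dub09, Section 3.2] for the change of measure.

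Thus $M$ is a positive local martingale under $P$, and $1/M$ is one under $P'$. Under either law, $M_t$ has a limit in $[0,\infty]$ as $t\uparrow\tau$.

On $\{\gamma\cap A=\emptyset\}$, apply (18) with $X=A$ and $z=\gamma(\tau)$. It shows that $\Psi_t'(0)\to1$ along a sequence $t\uparrow\tau$. Every loop in $D$ that meets both $A$ and $\gamma$ meets $\gamma[0,\tau]$. So the limit of $M_t$ is $e^{-\lambda\Lambda(\gamma)}$, which is positive and finite.

Now stop at $\tau$, or earlier if $M$ leaves $(1/j,j)$ or the curve comes within $1/j$ of $A$. On the event considered, this stopping time equals $\tau$ for all large $j$, almost surely under both laws. Monotone convergence gives the asserted density, with $C_0=1/M_0$, for the curve up to time $\tau$. After $\tau$, both curves continue as SLE in the same domain. ∎

*Proof of (ii).* Choose two arcs close to $\eta$, one on each side, that cut off closed regions $X_+$ and $X_-$. Arrange that these regions are disjoint from $\eta$, that each meets only one boundary arc, and that together they cover $\overline D\setminus N_\varepsilon(\eta)$.

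With positive probability, SLE follows a given simple arc within any prescribed accuracy until it comes near the end of that arc [MW17, Lemma 2.3]. So for each $\varepsilon'>0$, with positive probability $\gamma$ comes within $\varepsilon'$ of $b$ before it meets $X_+\cup X_-$.

At that time each $X_\pm$ has either been swallowed, and cannot be hit later, or satisfies (18) with $z=b$. For $\kappa<8$ the trace is transient and almost surely avoids any given boundary point other than its endpoints [RS05]. By scaling, the conditional probability of hitting $X_+\cup X_-$ afterwards tends to zero with $\varepsilon'$. For small $\varepsilon'$ it is less than one. ∎
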